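\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\providecommand{\norm}[1]{\pmb{\lVert}#1\pmb{\rVert}}
\providecommand{\normu}[1]{\pmb{|}#1\pmb{|}}
\providecommand{\normf}[1]{\pmb{|}#1\pmb{|}_{*}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Water waves and a submerged body of arbitrary shape]
{Uniqueness and a frequency-uniform estimate for the water wave problem with a submerged body of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-dimensional linear water wave problem in deep water is shown to be uniquely solvable at every frequency for one submerged body of any shape. We bound the solution by the data with a constant independent of the frequency. The constant grows at most exponentially in the ratio of the size of the body to its submergence, and at most cubically for convex bodies. Both types of growth occur.
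\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Boundary value problem}
Let $S$ be a smooth Jordan curve in $\mathbb R^2_+=\{x_2>0\}$ and let $B$ be the body which it bounds. Water fills $\Omega=\mathbb R^2_+\setminus\overline B$, and its free surface is $\Gamma=\{x_2=0\}$. With $n$ the unit normal pointing out of $\Omega$ and $\nu>0$, consider
\begin{equation}\label{bvp}
-\Delta u=f\ \text{in }\Omega,\qquad \partial_nu=g_1\ \text{on }S,\qquad \partial_nu-\nu u=g_2\ \text{on }\Gamma .
\end{equation}
Write $\|\cdot\|_\Xi$ for the norm of $L_2(\Xi)$ and put
$$\norm v^2=\|\nabla v\|_\Omega^2+\nu\|v\|_\Gamma^2 .$$
By a solution we mean a weak solution subject to the radiation condition
\begin{equation}\label{rad}
u=d^+U^++d^-U^-+v,\qquad U^\pm=\chi(\pm\nu x_1)e^{\mp i\nu x_1-\nu x_2},\qquad \norm v<\infty .
\end{equation}
Here $d=(d^+,d^-)\in\mathbb C^2$, and $\chi$ is smooth, with $\chi(t)=0$ for $t<1$ and $\chi(t)=1$ for $t>3$.

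Uniqueness for all $\nu$ was proved by Ursell \cite{U} for a disc, by Maz'ya \cite{M} under the condition
$$x_1(x_1^2-x_2^2)n_1+2x_1^2x_2n_2\ge0\quad\text{on }S$$
(see also \cite{H}), and by Simon and Ursell \cite{SU} for bodies confined between lines inclined at $45^\circ$. Further sufficient conditions, which may involve $\nu$, are given in \cite{KMV,MM}. On the other hand, M.~McIver \cite{McI} constructed a \emph{pair} of submerged bodies for which uniqueness fails. To our knowledge, the case of one body of general shape has remained open.

\subsection{Description of the main result}
Suppose that
$$B\subset\{|x_1|<L,\ h<x_2<H\},\qquad h>0,$$
let $\kappa$ bound the modulus of the curvature of $S$, and set
$$\ell=L+H,\qquad \lambda=\ell/h,\qquad \tau=\ell+\nu^{-1}.$$
The letter $c$ denotes positive absolute constants. We use the weights of Kamotski and Maz'ya \cite{KM},
$$\gamma_0^2=(L^2+\nu^{-2}+|x|^2)^{-1},\qquad \gamma_1^2=\tau^{-1},\qquad \gamma_2^2=\nu(1+\nu^2x_1^2)^{-1},$$
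and for $F=(f,g_1,g_2)$ we put
\begin{align*}
\normu u^2&=\|\gamma_0u\|_\Omega^2+\nu^{-2}\|\gamma_0\nabla u\|_\Omega^2+\|\gamma_1u\|_S^2+\|\gamma_2u\|_\Gamma^2,\\
\normf F^2&=\|\gamma_0^{-1}f\|_\Omega^2+\|\gamma_1^{-1}g_1\|_S^2+\|\gamma_2^{-1}g_2\|_\Gamma^2 .
\end{align*}
The closest earlier result is \cite[Theorem 1.1]{KM}. It assumes that $x_1n_1\le0$ on $S$ and that Maz'ya's condition holds with $x_2$ replaced by $x_2-\varepsilon$, where $0<\varepsilon\le h$. It then bounds $\normu u$ by
\begin{equation}\label{old}
c\,h^{-2}\varepsilon^{-2}(1+\kappa\tau)^4(1+\nu h)^6\nu^3\tau^7
\end{equation}
times a norm of $F$ which, in addition to $\normf F$, contains derivatives of $g_1$ and $g_2$.

We remove both geometric conditions, the derivatives of the data and the dependence on $\nu$. Two characteristics of the body enter the result. The first is the capacity
$$\capa B=\inf\{\|\nabla w\|_\Omega^2:\ w=1\text{ on }S,\ w=0\text{ on }\Gamma\}.$$
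Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$. The test function $\vartheta(|x|/\ell)\min\{1,x_2/(h+(|x_1|-L)_+)\}$ gives
\begin{equation}\label{cap}
\capa B\le 2L/h+c\log(1+\lambda)\le c\lambda .
\end{equation}
The second is the least $K\ge1$ such that
\begin{equation}\label{K}
\|\gamma_0w\|_\Omega^2+\|\gamma_1w\|_S^2\le K^2\norm w^2\quad\text{for all $w$ and all $\nu>0$}.
\end{equation}
It is finite for every $B$ (Lemma \ref{LK}).

Call $B$ \emph{horizontally convex} if almost every horizontal line meets $S$ in at most two points. Then $S$ consists of two arcs along which $x_2$ is monotone, with $n_1\ge0$ on the left arc and $n_1\le0$ on the right one. Convex bodies have this property. So do bodies with $x_1n_1\le0$, because the signs of $n_1$ at successive crossings with a transversal horizontal line are $+,-,+,\dots$

\begin{theorem}\label{main}
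For every $B$, every $\nu>0$ and every $F$ with $\normf F<\infty$, problem \eqref{bvp}, \eqref{rad} has exactly one solution. It satisfies
\begin{equation}\label{est}
\normu u\le cK^2M\normf F,\qquad |d|\le cKM^{1/2}\normf F,
\end{equation}
where
$$M=\lambda^3e^{13\capa B}\le(2\lambda)^ce^{26L/h}.$$
If $B$ is horizontally convex, then \eqref{est} holds with $M=\lambda^3$, and $K^2\le c(1+\kappa\ell)$. If $B$ is convex, then moreover $K\le c$.
\end{theorem}

Thus, under the first condition of \cite{KM} alone, \eqref{old} is replaced by $c(1+\kappa\ell)(\ell/h)^3$. For comparison, \eqref{old} is at least $c(1+\kappa\tau)^4(\tau/h)^4(\nu\tau)^3$ and is unbounded both as $\nu\to0$ and as $\nu\to\infty$.

By \cite{McI}, the connectedness of $B$ cannot be dropped. Let $C(B,\nu)$ be the best constant in $\normu u\le C\normf F$. Testing with a wide bump supported far from $B$ and $\Gamma$ gives $C(B,\nu)\ge c$ for all $\nu$, so the dependence on $\nu$ in \eqref{est} is optimal. The next theorem concerns the dependence on the geometry.

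\begin{theorem}\label{sharp}
{\rm(a)} There are convex bodies with $h=1$, $H=3$ and $L\to\infty$ such that $\sup_\nu C(B,\nu)\ge cL^3$.

{\rm(b)} There are bodies with $h,H$ fixed, $\kappa,K$ bounded and $L\to\infty$ such that $\sup_\nu C(B,\nu)\ge e^{cL}$.
\end{theorem}

We do not claim that the numerical factor in the exponent of $M$ is the best one.

\subsection{Plan of the paper}
Section 2 contains facts about the half-plane and the scattering coefficients. In Section 3 we map $\Omega$ conformally onto a periodic strip and construct a holomorphic multiplier adapted to $B$. In Section 4 it yields an estimate on $\Gamma$ and uniqueness, which extends to a surface-piercing body. The remainder in \eqref{rad} is estimated in Section 5, and $K$ in Section 6. Section 7 completes the proofs of both theorems.

The use of multipliers in this problem is due to \cite{M}. Conformal maps have been combined with monotonicity of the resulting boundary coefficient for special geometries, see \cite{FG,Ku}. Our formula \eqref{herg} is a strip version of Robertson's representation of typically real functions \cite{R}. The new point is that it provides a multiplier for every body. Splitting off the waves and closing the estimate by the flux identity follows \cite{KM}.

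All the norms above are invariant under dilations. We therefore take $\nu=1$ in Sections 2--5 and 7.1.

\section{\bf Estimates in the half-plane and of scattering coefficients}

Test \eqref{bvp} with $\vartheta(|x|/t)\overline u$, take the imaginary part and let $t\to\infty$. This gives the flux identity (see \cite[Section 2]{KM})
$$|d|^2=2\Big|\im\Big(\int_\Omega f\overline u+\int_Sg_1\overline u+\int_\Gamma g_2\overline u\Big)\Big|,$$
and hence
\begin{equation}\label{flux}
|d|^2\le2\normu u\,\normf F .
\end{equation}

We use John's decomposition \cite{J}, as in \cite{KM0,KM}. On a union of vertical half-lines write $w=a(x_1)\Phi(x_2)+\Theta$, where $\Phi=\sqrt2e^{-x_2}$ and $\Theta(x_1,\cdot)\perp\Phi$. The form $\|\nabla w\|^2-\|w\|_\Gamma^2$ is then the sum of $\int(|a'|^2-|a|^2)dx_1$ and $\|\nabla\Theta\|^2-\|\Theta\|_\Gamma^2$. Since $\Theta(x_1,0)=-\int_0^\infty e^{-x_2}\partial_2\Theta\,dx_2$,
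\begin{equation}\label{john}
\|\Theta\|_\Gamma^2\le\tfrac12\|\partial_2\Theta\|^2 .
\end{equation}
We also need Hardy's inequality, valid for all $\nu>0$ and $0<t\le\infty$:
\begin{equation}\label{hardy}
\int_0^t\frac{|w|^2dx_2}{(\nu^{-1}+x_2)^2}\le c\Big(\nu|w(0)|^2+\int_0^t|\partial_2w|^2dx_2\Big).
\end{equation}

\begin{lemma}\label{free}
Let $m=\|(1+|x|)f\|_{\mathbb R^2_+}+\|(1+|x_1|)g_2\|_\Gamma<\infty$. The problem without a body has a unique solution $u_0=d_0^+U^++d_0^-U^-+v_0$, and
\begin{gather}
d_0^\pm=-i\int_{\mathbb R^2_+}fe^{\pm ix_1-x_2}dx-i\int_\Gamma g_2e^{\pm ix_1}dx_1,\label{dfree}\\
|d_0|+\norm{v_0}\le cm,\qquad \|\nabla u_0\|^2_{\{|x|<2t\}}\le ctm^2\quad(0<t\le1).\label{vfree}
\end{gather}
\end{lemma}

\begin{proof}
Decompose $u_0=a\Phi+\Theta$. By \eqref{john}, \eqref{hardy} and the Lax--Milgram lemma, $\Theta$ is uniquely determined and $\norm\Theta\le cm$. The function $a$ solves
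$$-a''-a=f_0:=\int_0^\infty f\Phi\,dx_2+\sqrt2g_2,\qquad \|(1+|x_1|)f_0\|_\Gamma\le cm,$$
and the radiation condition selects $a=\frac1{2i}\int e^{-i|x_1-t|}f_0(t)dt$. This gives \eqref{dfree}. For $x_1>0$ the function $a-d_0^+e^{-ix_1}/\sqrt2$ and its derivative are bounded by $\int_{x_1}^\infty|f_0|$, whose $L_2$ norm is at most $2\|x_1f_0\|_\Gamma$. The case $x_1<0$ is symmetric, and the first bound in \eqref{vfree} follows.

Both $f$ and $\partial_nu_0=u_0+g_2$ have local $L_2$ norms at most $cm$. By regularity for the Neumann problem, $u_0$ is bounded by $cm$ in $H^{3/2}\subset W^{1,4}$ on the half-disc $|x|<2$. H\"older's inequality gives the second bound.
\end{proof}

\begin{lemma}\label{decay}
Outside a half-disc, let $v$ be harmonic with $\nabla v\in L_2$ and $v|_\Gamma\in L_2$, and let $(\partial_n-1)v$ coincide there with a Schwartz function. Then for some constant $\alpha$, as $|x|\to\infty$,
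\begin{equation}\label{as}
v=\alpha\frac{x_2}{|x|^2}+O(|x|^{-2}),\qquad \nabla v=\alpha\nabla\frac{x_2}{|x|^2}+O(|x|^{-3}).
\end{equation}
\end{lemma}

\begin{proof}
After multiplication by a radial cut-off, $v$ is smooth in $\overline{\mathbb R^2_+}$, $f=-\Delta v$ has bounded support and $b=(\partial_n-1)v$ is a Schwartz function. Then $v$ is the sum of the Dirichlet Green potential of $f$ and the Poisson integral of $\varphi=v|_\Gamma$. The former satisfies \eqref{as} by odd reflection. The boundary condition reads
$$(|k|-1)\widehat\varphi(k)=\widehat b(k)+\int fe^{-ikx_1-|k|x_2}dx .$$
The right-hand side is continuous, smooth on each of the closed half-lines $\pm k\ge0$, and rapidly decreasing with its derivatives. It vanishes at $k=\pm1$ because $\widehat\varphi\in L_2$. Hence $\widehat\varphi$ has the same three properties. Integration by parts in
$$\frac1{2\pi}\int_0^\infty\big(\widehat\varphi(k)e^{ikz}+\widehat\varphi(-k)e^{-ik\overline z}\big)dk,\qquad z=x_1+ix_2,$$
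now gives \eqref{as} for the Poisson integral, with $\alpha=\widehat\varphi(0)/\pi$.
\end{proof}

\section{\bf Estimate of the conformal factor}

Let $B^*$ be the mirror image of $B$ in $\Gamma$ and $R=\operatorname{diam}(B\cup B^*)$. Then
$$2h\le R\le2\ell=2\lambda h .$$
In Sections 3--5 the origin is moved along $\Gamma$ to a point above $B$, so that $|x|\le R$ on $\overline B$. This does not change $|d|$.

The domain $\Omega$ is conformally equivalent to an annulus. So there are $p>0$ and a $p$-periodic holomorphic function $z(\zeta)$, $\zeta=\xi+i\eta$, which maps the strip $0<\eta<\pi$, taken modulo $p$, bijectively onto $\Omega$. We arrange that $\eta=\pi$ goes to $S$, that $\eta=0$ goes to $\Gamma\cup\{\infty\}$, and that $z(0)=\infty$. Since $\eta/\pi$ is the capacitary potential,
$$p=\pi\capa B\le c\lambda .$$
By reflection, $z$ is meromorphic and injective modulo $p$ in $|\eta|<\pi$. It is smooth up to $\eta=\pm\pi$, and $z=-\beta/\zeta+O(1)$ near $0$, with $\beta>0$. Put
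$$\rho(\xi)=z_\xi(\xi)>0,\qquad y(\xi)=\im z(\xi+i\pi)\in[h,R].$$
We identify $\xi\in(0,p)$ with $x_1=z(\xi)\in\Gamma$, so that $dx_1=\rho\,d\xi$. On $\Gamma$ a prime always denotes $d/dx_1$.

\begin{lemma}\label{Lrho}
We have
\begin{equation}\label{pois}
\frac1\rho=\frac1\pi\int_0^p\frac{y(t)\,dt}{|x_1-z(t+i\pi)|^2},\qquad \beta=\frac1\pi\int_0^py(t)\,dt,
\end{equation}
and $\rho=\rho_1+\rho_2$, where
\begin{equation}\label{herg}
\rho_1=\frac\beta4\sum_{m\in\mathbb Z}\frac1{\sinh^2\frac{\xi-mp}2},\qquad
\rho_2=\frac1{2\pi}\int_{\mathbb R}\frac{y(t)\,dt}{\cosh(\xi-t)+1}.
\end{equation}
Moreover,
\begin{gather}
\rho\ge h/\pi,\qquad \beta\rho\ge Rh/4,\label{low}\\
(|x_1|-R)_+^2\le\beta\rho\le(|x_1|+R)^2,\qquad R+|x_1|\le c\lambda\rho .\label{up}
\end{gather}
\end{lemma}

\begin{proof}
Apply the residue theorem to $(x_1-z(\zeta))^{-1}$ in a period rectangle of $|\eta|<\pi$. This gives the first formula in \eqref{pois}, and the limit $x_1\to\infty$ gives the second. Next,
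$$\im z=\frac\beta2\sum_m\frac{\sin\eta}{\cosh(\xi-mp)-\cos\eta}+\frac1{2\pi}\int_{\mathbb R}\frac{y(t)\sin\eta\,dt}{\cosh(\xi-t)+\cos\eta}.$$
Indeed, $\im z$ minus the first term is bounded and harmonic, with boundary values $0$ and $y$, and the second term is the Poisson integral of these values. Differentiation in $\eta$ at $\eta=0$ gives \eqref{herg}.

From \eqref{herg} we get $\rho\ge\rho_2\ge h/\pi$, and from \eqref{pois} we get $\rho\ge\pi h/p$. Thus $r\rho\ge h$, where $r=\min\{\pi,p/2\}$. The function $z$ is univalent in $|\zeta|<r$ and omits $B\cup B^*$. By Koebe's quarter theorem, applied to $1/(z-z_0)$ for an omitted value $z_0$, any two omitted values differ by at most $4\beta/r$. Hence $\beta\ge rR/4$, which proves \eqref{low}.

The two-sided bound in \eqref{up} follows from \eqref{pois}. The last bound follows from $\rho\ge h/\pi$ if $|x_1|\le2R$. Otherwise it follows from $\beta\rho\ge x_1^2/4$ and $\beta\le pR/\pi$.
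\end{proof}

Introduce the $p$-periodic function
$$E_0(\zeta)=-\sum_{m\in\mathbb Z}\frac1{\sinh(\zeta-mp)} .$$
It has positive imaginary part in $0<\eta<\pi$. It is real on both boundary lines, apart from simple poles at $mp$ and $mp+i\pi$. The following lemma is the key to the paper.

\begin{lemma}\label{LE}
There are $k>0$ and $x_0\in[-R,R]$ such that $E=kE_0$ satisfies on $\Gamma$
\begin{equation}\label{E}
(\rho E)'\ge\rho,\qquad 0<E'\le A,\qquad E=0\ \text{at }x_1=x_0,
\end{equation}
with $A=c(1+p)^2e^{2p}$. If $B$ is horizontally convex, then \eqref{E} holds with $A=1$ for $E=z(\zeta)-x_0$ and a suitable $x_0\in[-R,R]$.
\end{lemma}

\begin{proof}
1. On $(0,p)$ the function $E_0$ is increasing and odd about $p/2$, whereas $\rho_1$ is convex and even about $p/2$. Therefore $E_0\,\partial_\xi\rho_1\ge0$. Also $|\partial_\xi\rho_2|\le\rho_2$, because $y>0$ and the kernel in \eqref{herg} has this property. Put $t_m=\xi-mp$ and $s=\min_m|t_m|\le p/2$. Using $\sinh s\le se^s$, we obtain
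\begin{equation}\label{key}
(\rho E_0)'=\frac{\partial_\xi(\rho E_0)}\rho\ge\partial_\xi E_0-|E_0|\ge\sum_m\frac{\cosh t_m-|\sinh t_m|}{\sinh^2t_m}\ge\frac{e^{-3p/2}}{s^2}.
\end{equation}
By \eqref{herg} and the formula for $\beta$,
$$\beta e^{-s}s^{-2}\le\rho_1\le c\beta s^{-2},\qquad \rho_2\le c\beta(1+p^{-1}).$$
Hence $\beta e^{-p/2}\le s^2\rho\le c_0\beta(1+p)^2$ with an absolute $c_0$. Take $k=c_0\beta(1+p)^2e^{3p/2}$. Then \eqref{key} gives $(\rho E)'\ge\rho$, and $\partial_\xi E_0\le cs^{-2}$ gives $E'\le ck/(s^2\rho)\le A$.

The zero $x_0=z(p/2)$ is the median of the measure $dx_1/\rho$. By \eqref{pois} this measure is a superposition of Poisson kernels centred in $[-R,R]$. So $|x_0|\le R$.

2. Let $B$ be horizontally convex. It suffices to find $x_0\in[-R,R]$ with $(x_1-x_0)\rho'\ge0$. By \eqref{pois}, $(1/\rho)'$ is positive for $x_1<-R$ and negative for $x_1>R$. If no such $x_0$ exists, then $(1/\rho)'$ has the signs $+,-,+,-$ at some points $t_1<t_2<t_3<t_4$ of $\Gamma$.

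Regard $\eta$ as a function of $x$ and put $\psi=\partial_1\eta$. This harmonic function vanishes on $\Gamma$ and at infinity, $\partial_2\psi=(1/\rho)'$ on $\Gamma$, and $\psi=|\nabla\eta|n_1$ on $S$. By the maximum principle, each component of $\{\psi>0\}$ in $\Omega\cup S$ meets the open left arc of $S$. Likewise each component of $\{\psi<0\}$ meets the open right arc. So $t_1$ is joined to $t_3$ through $\{\psi>0\}$ and the open left arc, and $t_2$ is joined to $t_4$ through $\{\psi<0\}$ and the open right arc. These two paths in the half-plane are disjoint, which is impossible.
\end{proof}

From now on $E$ and $A\ge1$ are given by either part of Lemma \ref{LE}, and $Z=\rho E$ on $\Gamma$. Note that
\begin{equation}\label{Eb}
|E|\le A(R+|x_1|)\le cA\lambda\rho\quad\text{on }\Gamma,\qquad A^2\le ce^{13\capa B}\le ce^{c\lambda}.
\end{equation}

\section{\bf Estimate of the trace on the free surface}

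\begin{lemma}\label{mult}
Let $v$ be harmonic in $\Omega$, smooth in $\overline\Omega$ and subject to \eqref{as}, and let $\partial_nv=0$ on $S$. Put $g=(\partial_n-1)v$ on $\Gamma$. Then
\begin{equation}\label{trace}
\int_\Gamma\rho|v|^2dx_1\le4\int_\Gamma\frac{|(Zg)'|^2}{Z'}dx_1 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $v$ is real. The function $\Psi=v_\xi-iv_\eta$ is holomorphic and $p$-periodic in the strip. It is real on $\eta=\pi$, so it extends across this line. By \eqref{as}, $\Psi=-i\alpha_1+O(|\zeta|)$ near $0$, where $\alpha_1=\alpha/\beta$ is real. By Cauchy's theorem the numbers
$$I=\im\int_0^pE\Psi^2d\xi,\qquad e_0=\im\int_0^pE\,d\xi>0$$
do not depend on $\eta\in(0,\pi)$.

Let $\eta\to\pi$. If $E=z-x_0$, we get $I=\int_0^py\Psi^2d\xi\ge0$. If $E=kE_0$, then $E(\Psi^2-\Psi(i\pi)^2)$ is regular and real on $\eta=\pi$, and $I=e_0\Psi(i\pi)^2\ge0$.

Now let $\eta\to0$. The function $E(\Psi^2+\alpha_1^2)$ is bounded near the real line, and on this line $\im\Psi^2=-2v_\xi v_\eta=2\rho v_\xi\partial_nv$. Therefore
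\begin{equation}\label{pos}
2\int_\Gamma Zv'\partial_nv\,dx_1=I+e_0\alpha_1^2\ge0 .
\end{equation}
Substitute $\partial_nv=v+g$ and integrate by parts. There are no terms at infinity, since $Z=O(|x_1|^3)$ and $v,g=O(x_1^{-2})$ on $\Gamma$. We obtain
$$\int_\Gamma Z'v^2dx_1\le-2\int_\Gamma(Zg)'v\,dx_1,$$
with a finite left-hand side. It remains to use the Cauchy--Schwarz inequality and $Z'\ge\rho$.
\end{proof}

\begin{corollary}\label{uniq}
The homogeneous problem \eqref{bvp}, \eqref{rad} has only the trivial solution.
\end{corollary}

\begin{proof}
By \eqref{flux}, $d=0$. Lemmas \ref{decay} and \ref{mult} give $u=0$ on $\Gamma$. Then $\partial_nu=0$ on $\Gamma$ as well, and so $u=0$.
\end{proof}

\begin{rem}
The corollary also holds for one surface-piercing body, without John's condition \cite{J} or the assumption of \cite{MOT} that the wetted contour is a graph. Let $\Omega\subset\mathbb R^2_+$ be a Lipschitz domain bounded by two rays of the $x_1$-axis and by an arc $S$ joining their ends. A solution of the homogeneous problem again has $d=0$ and satisfies \eqref{as}, and we may take it real.

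Map the whole strip onto $\Omega$ so that $\eta=\pi$ goes to $S$ and $z(0)=\infty$. Formula \eqref{herg} holds with only the term $m=0$. For $E=-1/\sinh\zeta$, the computation \eqref{key} gives $\partial_\xi(\rho E)>0$ for $\xi\ne0$. Since $\norm u<\infty$, there are $T_j\to\infty$ such that $\rho u^2+\int_0^\pi|\Psi|^2d\eta\to0$ at $\xi=\pm T_j$. Repeating the proof of \eqref{pos} in the rectangles $|\xi|<T_j$ gives $\int_{\mathbb R}\partial_\xi(\rho E)u^2d\xi\le0$. Hence $u=0$.
\end{rem}

\section{\bf Estimate of the remainder}

For $q\in L_2(S)$ put
$$N(q)=\sup\Big\{\Big|\int_Sqw\Big|:\ w=0\text{ on }\Gamma,\ \|\nabla w\|_\Omega\le1\Big\}.$$
If $B\subset\{|x|\le t\}$ and $t\le2\ell$, let
$$\theta(x)=\vartheta(|x|/t)\big(1-\vartheta(2x_2/h)\big).$$
Then $\theta=1$ on $\overline B$, $|\nabla\theta|\le c/h$, $\|\nabla\theta\|_\Omega^2\le c\lambda$, and
\begin{equation}\label{exp}
\int_{\supp\theta}e^{-x_2}dx\le4te^{-h/2}\le\frac{c\ell}{1+h}.
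\end{equation}
Friedrichs' inequality in the layer $x_2<h$ and in the half-annulus $t<|x|<2t$ gives
\begin{equation}\label{cut}
\|w\nabla\theta\|_\Omega^2\le c\big(\|\nabla w\|_\Omega^2+h^{-1}\|w\|_\Gamma^2\big).
\end{equation}
We shall combine this with Green's formula
\begin{equation}\label{green}
\int_Sw\,\partial_nU=\int_\Omega\big(\nabla U\cdot\nabla(\theta w)+\theta w\Delta U\big).
\end{equation}
In this section $t=R$.

We replace $U^\pm$ by harmonic functions. Fix an entire function $Y$ with $\widehat Y\in C_0^\infty(-\frac12,\frac12)$ and $\int_{\mathbb R}Y=1$. Put $X(z)=\int_0^\infty Y(z+s)ds$, $\sigma=1+R$ and
$$V^-(x)=e^{iz}X(z/\sigma),\quad z=x_1+ix_2,\qquad V^+(x)=V^-(-x_1,x_2).$$
The function $Y$ and its derivatives are $O(e^{|\im z|/2}(1+|z|)^{-j})$ for every $j$. Consequently
\begin{equation}\label{V}
|V^\pm|+|\nabla V^\pm|\le ce^{-x_2/2},\qquad \norm{V^\pm-U^\pm}<\infty .
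\end{equation}
On $\Gamma$ we have $(\partial_n-1)V^-=i\sigma^{-1}e^{ix_1}Y(x_1/\sigma)$.

\begin{theorem}\label{Trem}
Let $u$ be a solution with $F=(0,q,0)$, and let $v=u-d^+V^+-d^-V^-$. Then
\begin{equation}\label{remest}
\norm v^2\le cA^2\lambda^3D^2,\qquad\text{where}\quad D^2=\frac{1+h}\ell N(q)^2+|d|^2 .
\end{equation}
\end{theorem}

\begin{proof}
1. The function $b=(\partial_n-1)v$ on $\Gamma$ is a Schwartz function, and
\begin{equation}\label{b}
|b|+|b'|\le c|d|\sigma^{-1}(1+|x_1|/\sigma)^{-4}.
\end{equation}
Let $w$ be the harmonic function with finite Dirichlet integral such that $w=0$ on $\Gamma$ and $\partial_nw=\partial_nv$ on $S$. Then $N_1:=\|\nabla w\|_\Omega=N(\partial_nv)$. By \eqref{exp}--\eqref{V}, $N(\partial_nV^\pm)^2\le c\ell/(1+h)$. Therefore
\begin{equation}\label{N1}
(1+h^{-1})N_1^2\le c\lambda D^2 .
\end{equation}
Let $G(\xi)=w_\eta(\xi,0)=\sum G_ke^{ik\xi}$, where $k\in(2\pi/p)\mathbb Z$. Then $w=\sum G_ke^{ik\xi}k^{-1}\sinh k\eta$, the term with $k=0$ being $G_0\eta$. Hence
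\begin{equation}\label{G}
N_1^2=p\sum|G_k|^2\int_0^\pi\cosh2k\eta\,d\eta\ge\pi\int_0^p(|G|^2+|G_\xi|^2)d\xi .
\end{equation}
By Lemma \ref{decay} for $v$ and odd reflection for $w$, the function $\tilde v=v-w$ satisfies the assumptions of Lemma \ref{mult}, with $g=b+G/\rho$. Let $\varphi=v|_\Gamma=\tilde v|_\Gamma$. From \eqref{low} and \eqref{b}--\eqref{G} we get $\|g\|_\Gamma^2\le c\lambda D^2$. So Green's formula gives
\begin{equation}\label{en}
\|\nabla\tilde v\|_\Omega^2=\|\varphi\|_\Gamma^2+\re\int_\Gamma g\overline\varphi\le2\|\varphi\|_\Gamma^2+c\lambda D^2,
\end{equation}
and hence
\begin{equation}\label{en2}
\norm v^2\le c\|\varphi\|_\Gamma^2+c\lambda D^2 .
\end{equation}

2. We estimate the right-hand side of \eqref{trace}, where $Zg=EG+Zb$. By \eqref{E}, \eqref{Eb} and \eqref{G},
$$\int_\Gamma\frac{|(EG)'|^2}{Z'}dx_1\le\int_0^p\Big|E'G+\frac E\rho G_\xi\Big|^2d\xi\le cA^2\lambda^2N_1^2 .$$
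Since $\int Z'|b|^2=-2\re\int Zb'\overline b$, we have $\int Z'|b|^2\le4\int Z^2|b'|^2/Z'$. Thus, by \eqref{up}, \eqref{Eb} and \eqref{b},
$$\int_\Gamma\frac{|(Zb)'|^2}{Z'}dx_1\le10\int_\Gamma\rho E^2|b'|^2dx_1\le cA^2\frac{\sigma^3}\beta|d|^2 .$$
Lemma \ref{mult} and \eqref{N1} now yield
\begin{equation}\label{wt}
\int_\Gamma\rho|\varphi|^2dx_1\le cA^2\Big(h\lambda^3D^2+\frac{\sigma^3}\beta|d|^2\Big).
\end{equation}
Together with \eqref{low} and \eqref{en2}, this gives
\begin{equation}\label{pre}
\norm v^2\le cA^2\Big(\lambda^3D^2+\frac{\sigma^3}{Rh}|d|^2\Big).
\end{equation}
We distinguish three cases by means of a small absolute constant $\delta$ and a large absolute constant $c_1$.

3. \emph{Low frequencies: $R^2<\delta h$.} Then $2R\le R^2/h<\delta$ and $\sigma\le2$. Apply the Poincar\'e and trace inequalities in the rectangles $\{|x_1|<2R,\ 0<x_2<h\}$ and $\{R<\pm x_1<2\delta,\ 0<x_2<\delta\}$, all of which lie in $\Omega$:
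\begin{align*}
\int_{|x_1|<R}|\varphi|^2&\le c\int_{R<|x_1|<2R}|\varphi|^2+c\frac{R^2}h\|\nabla\tilde v\|_\Omega^2,\\
\int_{R<|x_1|<\delta}|\varphi|^2&\le c\int_{\delta<|x_1|<2\delta}|\varphi|^2+c\delta\|\nabla\tilde v\|_\Omega^2 .
\end{align*}
By \eqref{en} we can fix $\delta$ so small that
$$\|\varphi\|_\Gamma^2\le c\int_{|x_1|>\delta}|\varphi|^2+c\lambda D^2 .$$
For $|x_1|>\delta$ we have both $\rho\ge h/\pi$ and $\beta\rho\ge\delta^2/4$. So \eqref{wt} and \eqref{en2} give \eqref{remest}.

4. \emph{High frequencies: $h>c_1\lambda$.} Then $1\le\lambda\le h$ and $R\le2h^2$. The function $(1-\theta)u$, extended by zero to $B$, solves the problem without a body, with $f=2\nabla\theta\cdot\nabla u+u\Delta\theta$ and $g_2=0$. Put $P^\pm=e^{\pm ix_1-x_2}$. By \eqref{dfree}, \eqref{cut} and \eqref{V},
$$|d^\pm|=\Big|\int_\Omega\nabla\theta\cdot(P^\pm\nabla u-u\nabla P^\pm)\Big|\le cR^{1/2}e^{-h/2}\big(\norm v+\lambda^{1/2}|d|\big).$$
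For large $c_1$ it follows that $|d|^2\le ch^2e^{-h}\norm v^2$, while $A^2\le ce^{h/2}$ by \eqref{Eb}. The last term in \eqref{pre} then contributes at most $ch^5e^{-h/2}\norm v^2$. We fix $c_1$ so large that it is absorbed by the left-hand side.

5. \emph{Intermediate frequencies: $R^2\ge\delta h$ and $h\le c_1\lambda$.} Here
$$\frac1{Rh}=\Big(\frac h{R^2}\Big)^2\Big(\frac Rh\Big)^3\le c\lambda^3,\qquad \frac{R^2}h\le4\lambda^2h\le c\lambda^3 .$$
Thus $\sigma^3/(Rh)\le c\lambda^3$, and \eqref{pre} gives \eqref{remest}.
\end{proof}

\section{\bf Estimate of the embedding constant}

We return to the original origin. In this section $\nu>0$ is arbitrary.

\begin{lemma}\label{LK}
The constant $K$ is finite. If $B$ is horizontally convex, then $K^2\le c(1+\kappa\ell)$. If $B$ is convex, then $K\le c$.
\end{lemma}

\begin{proof}
1. We have $\gamma_0\le c\min\{L^{-1},(\nu^{-1}+x_2)^{-1}\}$. By \eqref{hardy}, the integral of $(\nu^{-1}+x_2)^{-2}|w|^2$ over $\{|x_1|>L\}\cup\{x_2<h\}$ is at most $c\norm w^2$. On a horizontal line meeting $S$ in at most two points, the integrals over its part in $\Omega$ satisfy
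\begin{equation}\label{hor}
\int_{|x_1|<L}|w|^2dx_1\le c\int_{L<|x_1|<2L}|w|^2dx_1+cL^2\int|\partial_1w|^2dx_1 .
\end{equation}
This proves $\|\gamma_0w\|_\Omega\le c\norm w$ for horizontally convex $B$. For general $B$ it proves the same bound outside the rectangle $\{|x_1|<L,\ h<x_2<H\}$.

Inside that rectangle $\gamma_0^2\le C/\tau$, where $C$ denotes constants independent of $\nu$. In the bounded Lipschitz domain $\Pi=\Omega\cap\{|x_1|<2\ell,\ x_2<2\ell\}$,
$$\|w\|_\Pi^2+\|w\|_S^2\le C(\|\nabla w\|_\Omega^2+\|w\|_\Gamma^2)\le C\tau\norm w^2 .$$
Hence $K<\infty$.

2. Let $B$ be horizontally convex. Integration along vertical segments in $|x_1|>L$, followed by \eqref{hor}, gives
$$\|w\|_\Pi^2\le c(\ell\|w\|_\Gamma^2+\ell^2\|\nabla w\|_\Omega^2)\le c\ell\tau\norm w^2 .$$
Put $r=\min\{\ell,(2\kappa)^{-1}\}$, or $r=\ell$ if $B$ is convex. From $x\in S$ draw a segment into the water. If $|n_1(x)|\ge\frac12$, take it horizontal, of length $\ell$. Otherwise take it vertical, of length $r$, stopping at $\Gamma$ if it gets there.

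These segments do not meet $S$ again. This is clear for the horizontal ones, and for all of them if $B$ is convex. Suppose that a vertical segment in $\Omega$ joins $x$ to $\tilde x\in S$. It lies entirely to one side of $B$, so $x$ and $\tilde x$ belong to the same monotone arc. Between them this arc has a point with $n_2=0$, whereas $|n_2(x)|>\sqrt3/2$. Since $|dn_2|\le\kappa|dx_2|$ along $S$, we get $|x-\tilde x|\ge\sqrt3/(2\kappa)>r$.

Almost every point of $\Pi$ lies on at most three segments. Integrating the one-dimensional trace inequality over $S$, we obtain
$$\|w\|_S^2\le c\big(r^{-1}\|w\|_\Pi^2+\ell\|\nabla w\|_\Omega^2+\|w\|_\Gamma^2\big)\le c\frac\ell r\tau\norm w^2 .$$
This gives both bounds for $K$.
\end{proof}

\section{\bf Proof of the main results}

\subsection{Proof of Theorem \ref{main}}
Let $\nu=1$, and let $u$ be a solution. Extend $f$ by zero to $B$ and take $u_0$ from Lemma \ref{free}; there $m\le c\normf F$. Then $u-u_0$ is a solution with the data $(0,q,0)$, where $q=g_1-\partial_nu_0\in L_2(S)$. We claim that
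\begin{equation}\label{Nq}
N(q)^2\le cK^2\frac\ell{1+h}\normf F^2 .
\end{equation}
Let $w=0$ on $\Gamma$ and $\|\nabla w\|_\Omega\le1$. Take $\theta$ centred at the original origin, with $t=\ell$. By \eqref{green} and \eqref{cut},
$$\Big|\int_Sqw\Big|\le\Big|\int_Sg_1w+\int_\Omega f\theta w\Big|+c\|\nabla u_0\|_{\supp\theta}.$$
If $\ell\ge1$, then $\ell/(1+h)\ge\frac12$, and \eqref{Nq} follows from \eqref{K}, \eqref{exp} and the first bound in \eqref{vfree}. If $\ell<1$, use \eqref{K} with $1/\ell$ in place of $\nu$. It gives $\|\theta w\|_\Omega^2+\|w\|_S^2\le cK^2\ell$, and \eqref{Nq} follows from the second bound in \eqref{vfree}.

By Theorem \ref{Trem}, the remainder $v$ of $u-u_0$ satisfies
\begin{equation}\label{vfin}
\norm v\le cA\lambda^{3/2}\big(K\normf F+|d|\big).
\end{equation}
Thus $u=v+v_0+U$, where $U$ is a combination of $U^\pm$ and $V^\pm$, and
$$|U|+|\nabla U|\le c(\normf F+|d|)e^{-x_2/2}.$$
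Inserting the capacitary potential in \eqref{K}, we see that the length of $S$ satisfies $\gamma_1^2|S|\le K^2\capa B\le cK^2\lambda$. Hence $\normu U\le cK\lambda^{1/2}(\normf F+|d|)$. Also $\normu{v+v_0}\le cK\norm{v+v_0}$ by \eqref{K}. Altogether,
$$\normu u\le cKA\lambda^{3/2}\big(K\normf F+|d|\big).$$
Combined with \eqref{flux}, this gives \eqref{est} with $M=A^2\lambda^3$. The stated values of $M$ and $K$ follow from \eqref{cap}, \eqref{Eb} and Lemmas \ref{LE} and \ref{LK}.

Uniqueness is Corollary \ref{uniq}. For a totally submerged smooth body and data $(0,q,0)$ with smooth $q$, uniqueness implies existence \cite[Chapter 2]{KMV}. By \eqref{est} and \eqref{vfin} we can pass to the limit and obtain a solution for every $q\in L_2(S)$. Adding $u_0$ gives a solution for every $F$. \qed

\subsection{Proof of Theorem \ref{sharp}(a)}
Let $B$ be the rectangle $(1-L,L-1)\times(1,3)$ completed by two fixed caps to a smooth convex body in $|x_1|<L$, symmetric about $x_1=0$. We construct a standing wave which is large above $B$ and small at infinity.

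Put $\Pi=\Omega\cap\{0<x_1<2L\}$, $\Pi'=\Omega\cap\{x_1>2L\}$, and let $\Gamma_0,\Gamma'$ be their free surfaces. Let $\mathcal H_\nu$ consist of the real, locally $H^1$ functions $w$ on $\Omega\cap\{x_1>0\}$ with the following properties: $w=0$ for $x_1=0$, $\nabla w\in L_2(\Pi)$, and
$$w=ae^{-\nu x_2}+\Theta\ \text{ in }\Pi',\qquad a=\text{const},\quad \Theta(x_1,\cdot)\perp e^{-\nu x_2},\quad\nabla\Theta\in L_2(\Pi').$$
By \eqref{john}, rescaled, the form
$$Q_\nu(w)=\|\nabla w\|_\Pi^2+\|\nabla\Theta\|_{\Pi'}^2-\nu\|\Theta\|_{\Gamma'}^2\ge\|\nabla w\|_\Pi^2+\tfrac12\|\nabla\Theta\|_{\Pi'}^2$$
defines a Hilbert norm on $\mathcal H_\nu$. The minimum $\mu(\nu)$ of $Q_\nu(w)/\|w\|_{\Gamma_0}^2$ is attained, because the trace on $\Gamma_0$ is compact.

Friedrichs' inequality in $(0,2L)\times(0,1)$ gives $\mu\ge cL^{-2}$. The function equal to $\sin(\pi x_1/(L-1))$ in $(0,L-1)\times(0,1)$ and to zero elsewhere gives $\mu\le cL^{-2}$. Moreover, $\mu$ is continuous. Indeed, let $\psi\in C_0^\infty(\{|x_1|<2L\})$ equal $1$ near $\overline B$. For small $|\epsilon|$, the substitution $x_2\mapsto x_2(1+\epsilon(1-\psi(x)))$ maps $\mathcal H_\nu$ onto $\mathcal H_{(1+\epsilon)\nu}$ and changes the quotient by a factor $1+O(\epsilon)$. Hence $\mu(\nu)=\nu$ for some $\nu\asymp L^{-2}$.

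Fix this $\nu$ and a minimizer $w$ with $\nu\|w\|_{\Gamma_0}^2=1$. Then $\|\nabla w\|_\Pi\le1$. Define a function $u_*$, odd in $x_1$, by
$$u_*=w\ \text{ in }\Pi,\qquad u_*=a\cos(\nu(x_1-2L))e^{-\nu x_2}+\Theta\ \text{ in }\Pi' .$$
The cosine has zero derivative at $x_1=2L$. So the Euler equation for $w$ and John's decomposition show that $u_*$ satisfies \eqref{bvp} with $F=0$.

Apply Green's formula in $\Pi$ to $u_*$ and $P=\sin(\nu x_1)e^{-\nu x_2}$. With $S_+=S\cap\{x_1>0\}$, it gives
$$\tfrac12|a|\cos2\nu L=\Big|\int_{S_+}w\,\partial_nP\Big|\le\int_{S_+}(\nu|n_1|+\nu^2L)|w| .$$
The collar of width $1$ along $S_+$ lies in $\Pi$ and has length $O(L)$, and $w$ vanishes at its ends. So the integral of $|w|$ over any unit arc of $S_+$ is at most $cL^{1/2}$. Since $n_1=0$ off the cap, for large $L$ we obtain
$$|a|\le c(\nu L^{1/2}+\nu^2L^{5/2})\le cL^{-3/2}.$$

Let $u$ be the solution of \eqref{bvp}, \eqref{rad} with $f=0$, $g_1=0$, and with $g_2=\nu u_*$ for $|x_1|<2L$ and $g_2=0$ elsewhere. Then $\normf F\asymp1$. Green's formula for $u$ and $u_*$ in $\Omega$ gives
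$$2=\int_\Gamma g_2u_*\le c|a||d| .$$
Thus $|d|\ge cL^{3/2}$, and $\normu u\ge cL^3$ by \eqref{flux}. \qed

\subsection{Proof of Theorem \ref{sharp}(b)}
We use the familiar mechanism of a defect mode in a spectral gap. For gaps in periodic channels see \cite{N}.

For small $h$ choose a smooth, even, $2$-periodic function $\omega$, constant near the integers, such that
$$h=\omega(1)\le\omega\le\omega(0)=1,\qquad |\omega'|\le2,\qquad \omega\asymp h+1-|x_1|\ \text{ on }[-1,1].$$
For a bounded basin $T$ with free surface $\Gamma_T$, ``eigenvalues'' will mean those of the quotient $\|\nabla w\|_T^2/\|w\|_{\Gamma_T}^2$. We also put
$$[w]_T^2=\|\nabla w\|_T^2+\|w\|_{\Gamma_T}^2,\qquad \mathfrak a_\nu(w,\psi)=\int_T\nabla w\cdot\nabla\psi-\nu\int_{\Gamma_T}w\psi .$$

By a vertical stretching, the cell $\{|x_1|<1,\ 0<x_2<\omega\}$ is bi-Lipschitz equivalent to the convex domain $\{|x_1|<1,\ 0<x_2<h+1-|x_1|\}$, uniformly in $h$. So its second eigenvalue is at least $3\mu_0$, with an absolute $\mu_0>0$. With Dirichlet conditions on the two lateral sides, which have length $h$, its first eigenvalue is $O(1/|\log h|)$, as a logarithmic cut-off shows. Fix $h$ so that this eigenvalue is less than $\mu_0$.

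By Dirichlet--Neumann bracketing, a chain $T'$ of any number of consecutive cells has no eigenvalues in $(\mu_0,3\mu_0)$. The spectral theorem then gives
\begin{equation}\label{gap}
[w]_{T'}\le c\sup_{[\psi]_{T'}\le1}|\mathfrak a_\nu(w,\psi)|\qquad\text{if }|\nu-2\mu_0|\le\mu_0/2 .
\end{equation}

Consider the basin
$$T=\{|x_1|<W+2J+1,\ 0<x_2<\omega((|x_1|-W)_+)\}.$$
Let $k\tanh k=2\mu_0$ and $w_0=\vartheta(2|x_1|/W)\cos(kx_1)\cosh(k(1-x_2))$. Then $|\mathfrak a_{2\mu_0}(w_0,\psi)|\le cW^{-1}[w_0]_T[\psi]_T$ for all $\psi$. We can therefore fix $W$ so that, for every $J$, the basin $T$ has an eigenvalue $\nu$ with $|\nu-2\mu_0|\le\mu_0/2$. Let $w$ be a corresponding eigenfunction with $[w]_T=1$.

For $1\le j\le J$ put $T_j=T\cap\{x_1>W+2j-1\}$ and $e_j=[w]_{T_j}^2$. Let $\theta_j(x_1)$ be translates of one smooth function, with $\theta_j$ rising from $0$ to $1$ over the flat piece of bottom at $x_1=W+2j$. On $T_j$, the equation for $w$ gives
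$$|\mathfrak a_\nu(\theta_jw,\psi)|=\Big|\int\nabla\theta_j\cdot(w\nabla\psi-\psi\nabla w)\Big|\le c(e_j-e_{j+1})^{1/2}[\psi]_{T_j},\qquad j<J .$$
By \eqref{gap}, $e_{j+1}\le c(e_j-e_{j+1})$. Hence $e_J\le e^{-c(J-1)}$, and the same holds at the left end of $T$.

Complete the rectangle $\{|x_1|<W+2J+2,\ h<x_2<2\}$ by fixed caps to a smooth convex body $B_0$, and put $B=B_0\setminus\overline T$. Then $S$ is a smooth Jordan curve with bounded curvature, and $L\asymp J$. The constant $K$ is bounded, by Lemma \ref{LK} for $B_0$ and integration along vertical segments in $T$.

The function $u=(1-\theta_J(|x_1|))w$, extended by zero, is a solution of \eqref{bvp}, \eqref{rad} with $g_1=g_2=0$ and $\normf F\le cJe^{-cJ}$. Since $\|w\|_{\Gamma_T}^2=(1+\nu)^{-1}$, we have $\normu u\ge\|\gamma_2u\|_\Gamma\ge c/J$ for large $J$. Thus $C(B,\nu)\ge e^{cL}$ for large $J$. \qed

\begin{thebibliography}{99}

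\bibitem{FG} G. F. Fitzgerald, R. H. J. Grimshaw, A note on the uniqueness of small-amplitude water waves travelling in a region of varying depth, \emph{Math. Proc. Cambridge Philos. Soc.} 86 (1979).

\bibitem{H} A. Hulme, Some applications of Maz'ja's uniqueness theorem to a class of linear water wave problems, \emph{Math. Proc. Cambridge Philos. Soc.} 95 (1984).

\bibitem{J} F. John, On the motion of floating bodies II, \emph{Comm. Pure Appl. Math.} 3 (1950), 45--101.

\bibitem{KM0} I. Kamotski, V. Maz'ya, On linear water wave problem in the presence of a critically submerged body, arXiv:1202.1217.

\bibitem{KM} I. Kamotski, V. Maz'ya, Estimate for a solution to the water wave problem in the presence of a submerged body, arXiv:1305.2375.

\bibitem{Ku} N. Kuznetsov, Uniqueness in the water-wave problem for bodies intersecting the free surface at arbitrary angles, \emph{C. R. M\'ecanique} 332 (2004), 73--78.

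\bibitem{KMV} N. Kuznetsov, V. Maz'ya, B. Vainberg, \emph{Linear Water Waves: A Mathematical Approach}, Cambridge University Press, 2002.

\bibitem{MOT} D. Maity, V. Ocqueteau, M. Tucsnak, Scattering of water waves in presence of a partially immersed obstacle, arXiv:2611.14215.

\bibitem{M} V. Maz'ya, Solvability of the problem on the oscillations of a fluid containing a submerged body, \emph{J. Soviet Math.} 10 (1978), 86--89.

\bibitem{McI} M. McIver, Trapped modes supported by submerged obstacles, \emph{Proc. R. Soc. Lond. A} 456 (2000), 1851--1860.

\bibitem{MM} O. V. Motygin, P. McIver, A uniqueness criterion for linear problems of wave-body interaction, \emph{IMA J. Appl. Math.} 68 (2003), 229--250.

\bibitem{N} S. A. Nazarov, Opening gaps in the spectrum of the water-wave problem in a periodic channel, \emph{Comput. Math. Math. Phys.} 50 (2010).

\bibitem{R} M. S. Robertson, On the coefficients of a typically-real function, \emph{Bull. Amer. Math. Soc.} 41 (1935), 565--572.

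\bibitem{SU} M. J. Simon, F. Ursell, Uniqueness in linearized two-dimensional water-wave problems, \emph{J. Fluid Mech.} 148 (1984), 137--154.

\bibitem{U} F. Ursell, Surface waves on deep water in the presence of a submerged circular cylinder I, II, \emph{Proc. Cambridge Philos. Soc.} 46 (1950), 141--158.

\end{thebibliography}

\end{document}
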